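\documentclass[12pt]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\def\QQ{\mathbb{Q}}
\def\CC{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\Qb{\bar{\mathbb{Q}}}
\def\ay{\mathbf{i}}
\def\cx{\mathcal{X}}
\def\cv{\mathcal{V}}
\def\gr{\mathrm{Gr}^W}
\def\DM{\mathrm{DM}}
\def\Hom{\mathrm{Hom}}
\def\Ext{\mathrm{Ext}}
\def\reg{\mathrm{reg}}
\def\RG{R\Gamma}

\begin{document}

\title{Zeta values at points of maximal unipotent monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
At a point of maximal unipotent monodromy, the asymptotic constants of the periods of a Calabi--Yau family over $\QQ$ are expected to be rational multiples of zeta values. We prove this for the constant of weight three, in every dimension and for every family with $h^{n-1,1}=1$. For tempered Landau--Ginzburg models whose Picard--Fuchs operator has minimal order, we also prove it for the constant of weight five, again in every dimension. This settles the question for such models in at most seven variables.

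No mirror, and no conjecture on algebraic cycles, is assumed. The limit motive is not known to be mixed Tate in these dimensions. We show instead that a power of its monodromy operator, suitably restricted, factors through a mixed Tate motive.
\end{abstract}

\maketitle

\section{Introduction}

Some years after Ap\'ery proved $\zeta(3)$ irrational, Candelas, de la Ossa, Green and Parkes \cite{COGP} found the same number in the periods of the mirror quintic. To see where it sits, consider a family of Calabi--Yau $n$-folds $X_t$ with maximal unipotent monodromy at $t=0$. Let $\Omega_t$ be a holomorphic $n$-form with nonzero limit, and $\delta$ a rational $n$-cycle whose period grows like $\log^nt$. Then
\begin{equation}\label{e1}
\int_\delta\Omega_t=b\cdot[z^n]\big(t^z\beta(z)\big)+o(1),\qquad \beta(z)=\exp(\lambda_1z+\cdots+\lambda_nz^n),
\end{equation}
for unique complex numbers $b\neq0$ and $\lambda_1,\dots,\lambda_n$. When the holomorphic period is $\sum_k\frac{(dk)!}{k!^d}t^k$, with $d=n+2$, one choice of $\delta$ gives
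\[
\beta(z)\equiv\frac{\Gamma(1+dz)}{\Gamma(1+z)^d},\qquad\text{so that}\qquad\lambda_j=(-1)^j\,\frac{d^j-d}{j}\,\zeta(j)\quad(2\le j\le n).
\]
For the quintic, $\lambda_3=-40\zeta(3)$.

If the Picard--Fuchs operator has the minimal possible order $n+1$, the $\lambda_j$ are well defined modulo $\QQ(j)=(2\pi\ay)^j\QQ$. They can be read in three ways:
\begin{itemize}
\item they determine the limiting mixed Hodge structure (LMHS) at $t=0$;
\item up to a rational series in $2\pi\ay z$, the series $1/\beta$ gives the first $n$ Frobenius constants of \cite{GZ,BV,Ke}, which in good cases are limits of ratios like Ap\'ery's;
\item if there is a mirror, they are predicted by its Gamma class.
\end{itemize}
The third reading suggests a statement in which no mirror appears (cf.\ \cite{De,GGK,dSKP}).

\medskip
\noindent\textbf{Zeta Value Conjecture.} \emph{If such a family and the point $t=0$ are defined over $\QQ$, then $\lambda_j\in\QQ\zeta(j)+\QQ(j)$ for $2\le j\le n$.}
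\medskip

Golyshev, Kerr and Sasaki \cite[\S6]{GKS} describe the mechanism that should lie behind statements of this kind. An extension class at the ``north pole'' $t=0$ is the regulator of an element in the $K$-theory of the ground field, and Borel's theorem then fixes it up to a rational factor. To obtain that element they either construct a cycle by hand or appeal to the Beilinson--Hodge conjecture. Two questions are left open by this.

\smallskip
\textbf{(1)} Can one produce the element of $K$-theory for an \emph{arbitrary} family, in dimensions where nothing is known about the motive of the singular fiber?

\textbf{(2)} What does temperedness, the $K$-theoretic condition imposed on Landau--Ginzburg (LG) models in \cite{GKS}, add?
\smallskip

We answer the first question in weight three. By a Calabi--Yau manifold we mean a smooth, projective, geometrically connected variety with trivial canonical bundle.

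\begin{thm}\label{tA}
Let $n\ge3$. Consider a family of Calabi--Yau $n$-folds with $h^{n-1,1}=1$, defined over $\QQ$, with maximal unipotent monodromy at a rational point. Then
\[
\lambda_2\in\QQ\pi^2\qquad\text{and}\qquad\lambda_3\in\QQ\zeta(3)+\QQ(3).
\]
\end{thm}

The answer to the second question is that temperedness is worth two more weights.

\begin{thm}\label{tB}
Let $n\ge3$, and let $\phi$ be a tempered Laurent polynomial in $n+1$ variables, with an LG-model defined over $\QQ$ \textup{(}Definition \ref{dLG}\textup{)} whose variable cohomology has rank $n+1$. Then
\[
\lambda_j\in\QQ\zeta(j)+\QQ(j)\qquad\text{for }2\le j\le\min(n,6).
\]
In particular, the Zeta Value Conjecture holds for these models when $n\le6$.
\end{thm}

Both theorems have versions over a number field $k$, with the regulators of $K_5(k)$ and $K_9(k)$ in place of $\zeta(3)$ and $\zeta(5)$. The first also has a version for arbitrary $h^{n-1,1}$. See Theorems \ref{t3} and \ref{t5}. We do not prove the conjecture in all weights: $\lambda_5$ for general families, and $\lambda_7$ for tempered ones, remain open.

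Earlier unconditional results on $\lambda_3$ and $\lambda_5$ proceed, as far as we know, by computing the periods. This has been done for toric hypersurfaces and complete intersections \cite{Ir,AGIS}, for degenerations of projective hypersurfaces \cite{AM}, and for families obtained by middle convolution \cite{dSKP}. For general threefolds, Kim and Yang \cite{KY} explain the appearance of $\zeta(3)$ by means of the limit motive, assuming conjectures on mixed motives. The closest unconditional argument is due to Vologodsky \cite{Vo}, who controls $\lambda_1$ by a $1$-motive extracted from the limit motive.

In \S\ref{S2} we collect the Hodge theory and birational geometry that we need, and in \S\ref{S3} we study the limit motive. The theorems are proved in \S\ref{S4} and \S\ref{S5}, and \S\ref{S6} describes where the method stops.

Here is the idea. The limit motive is assembled from the strata of the singular fiber. A stratum of dimension $y$ affects only the weights between $y$ and $2n-y$ in the LMHS. The two ends of the motive therefore involve only strata of small dimension. Those on which $\Omega$ has a nonzero residue are rationally connected, by a theorem of Koll\'ar and Xu, so their motives are known up to dimension three. The middle of the limit motive is inaccessible. However, the power $N^{n-3}$ of the monodromy logarithm carries everything below the top end into the bottom end. By the orthogonality in Bondarko's weight structure, it then factors through a motive built from the two ends alone. Temperedness lets us lengthen each end by one Tate class, and then $N^{n-5}$ suffices.

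\section{Maximal degenerations}\label{S2}

\subsection{The limiting mixed Hodge structure}\label{S21}

Let $k\subset\Qb$ be a number field and $C$ a smooth curve over $k$. Let $t$ be a regular function on $C$ whose divisor is a point $0\in C(k)$. We shrink $C$ around $0$ freely. Let $f\colon\cx^*\to C\setminus\{0\}$ be a smooth projective family of Calabi--Yau $n$-folds, with $n\ge3$.

Each embedding $\sigma\colon\Qb\to\CC$ gives a complex family. We write $H=H_\sigma$ for the LMHS of its $n$-th cohomology with respect to $t$, computed after a base change $t=s^e$ that makes the monodromy unipotent. We write $N$ for the logarithm of the unipotent part of the monodromy in $t$. It induces a morphism $H\to H(-1)$. The Jordan type of $N$ does not depend on $\sigma$, by comparison with $\ell$-adic cohomology. Throughout, the degeneration is \emph{maximal}, meaning that $N^n\ne0$.

The space $F^nH_\CC$ is a line, spanned by the limit $\omega$ of $\Omega_t$. It surjects onto $\gr_{2n}H_\CC$, which is nonzero and of type $(n,n)$. Hence $\gr_{2n}H$ and $W_0H$ have rank one. With a suitable sign convention for $N$, the main term of \eqref{e1} is $\delta\big(\exp(\frac{\log t}{2\pi\ay}N)\omega\big)$. Writing $\beta=\sum\beta_jz^j$, we therefore have
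\begin{equation}\label{e2}
\beta_j=\delta(e_j)/\delta(e_0)\quad(j\le n),\qquad\text{where }e_j:=(N/2\pi\ay)^{n-j}\omega\in F^j\cap W_{2j}.
\end{equation}

\begin{defn}
Let $m\le n$. The family has \emph{property $(S_m)$} if, for every $\sigma$, there is a $\QQ$-subvariation $\cv\subset R^nf_*\QQ$ containing $\Omega_t$ whose LMHS $V$ satisfies $\dim N^{n-m}V=m+1$. We then put
\[
G:=N^{n-m}V\subset H.
\]
\end{defn}

Thus $G$ is a mixed Hodge structure with graded pieces $\QQ(0),\dots,\QQ(-m)$. It is free of rank one over $R:=\QQ[N]/(N^{m+1})$, and $e_0,\dots,e_m$ is a basis of $G_\CC$.

\begin{example}\label{ex}
(a) If $\cv$ has rank $n+1$, then $(S_m)$ holds for all $m\le n$.

(b) Suppose that $h^{n-1,1}=1$. Then the only Hodge types $(p,q)$ in $H$ with $\max(p,q)\ge n-1$ are $(n,n)$ and $(n-1,n-1)$, each occurring once. So $\gr_{2n-1}H=\gr_{2n-3}H=0$, and $\gr_{2n-2}H$ has rank one. Hence $\gr_3H=0$, and every Jordan block but the longest has size at most $n-3$. It follows that $(S_3)$ holds, with $V=H$.
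\end{example}

\begin{lem}\label{lH}
Assume $(S_m)$.
\begin{enumerate}
\item[(a)] For $j\le m$, the class of $\lambda_j$ in $\CC/\QQ(j)$ is independent of $\delta$. Any representatives of these classes are realized by some $\delta$. Replacing $t$ by $ct$ subtracts $\log c$ from $\lambda_1$ and does not change the other $\lambda_j$.
\item[(b)] For even $j\le m$, we have $\lambda_j\in\QQ(j)$.
\item[(c)] Suppose that $m=2r+1$ and that $\lambda_j\in\QQ(j)$ for $j\le r$. Then $W_{2r}G$ and $G/W_{2r}G$ are split. The component of the extension class of $G$ in $\Ext^1(\gr_{2m}G,\gr_0G)$, identified with $\CC/\QQ(m)$ by means of $N^m$, is $\lambda_m$ up to a universal sign.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{e2}, $\beta$ modulo $z^{m+1}$ depends only on $\delta|_G$, which generates the $R$-module $G^\vee$. Composing $\delta$ with a unit $u(N)\in R^\times$ multiplies $\beta$ by $u(2\pi\ay z)/u(0)$. This proves (a), the last assertion being clear from \eqref{e1}.

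Choose a generator $g$ of $G$, and write $N^{n-m}\omega=\rho(N)g$ with $\rho\in R_\CC^\times$. A rational functional on $G$ that is nonzero on $W_0$ has the form $xg\mapsto[N^m](vx)$ for some $v\in R^\times$. Applying this to $\delta$, we see that $\beta(z)$ is a constant multiple of $(v\rho)(2\pi\ay z)$ modulo $z^{m+1}$.

A polarization $Q$ of $\cv$ gives a nondegenerate rational form
\[
S(N^{n-m}x,N^{n-m}y):=Q(x,N^{n-m}y)
\]
on $G$, for which $N$ is skew. Since $Q(F^n,F^1)=0$, we have $S(\rho g,N^i\rho g)=0$ for $i<m$. Let $v'\in R^\times$ represent the functional $S(g,\cdot)$. The vanishing just noted says that $v'(N)\rho(-N)\rho(N)$ is constant. So the even coefficients of $\log(\rho/\rho(0))$ are rational, which proves (b).

For (c), choose $\delta$ with $\lambda_1=\dots=\lambda_r=0$. Then $\beta_1=\dots=\beta_r=0$ and $\beta_m=\lambda_m$. The functionals $\delta\circ N^i$ form a rational basis of $G^\vee$, and $\delta(N^ie_j)=(2\pi\ay)^i\delta(e_0)\beta_{j-i}$. The two diagonal blocks of size $r+1$ in this matrix are diagonal, which gives the two splittings. The restriction of $\delta$ to $W_{2r}G$ is the projection to $\QQ(0)$, and $e_m\in F^m$ lifts a generator of the summand $\QQ(-m)_\CC$ of the quotient. The class in question is therefore $\pm\delta(e_m)/\delta(e_0)=\pm\lambda_m$.
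\end{proof}

\subsection{Essential strata}\label{S22}

We now work over $\Qb$. By \cite{KKMS}, after a base change $t=s^e$ the family extends to a projective morphism $\cx\to C$, with $\cx$ smooth and $X_0=\sum D_i$ a reduced simple normal crossing divisor. A \emph{stratum} is a connected component $Y$ of an intersection of some of the $D_i$. We write $Y^\circ$ for the complement in $Y$ of all smaller strata.

Let $\Omega$ generate the direct image of the relative canonical sheaf. Its divisor is $\sum a_iD_i$, with $a_i\ge0$ and $\min a_i=0$. Call $D_i$ \emph{essential} if $a_i=0$. Call a stratum essential if all the $D_i$ containing it are essential. These strata are the cells of the Kontsevich--Soibelman skeleton, and the next lemma comes from the study of that skeleton in \cite{NX,KX}.

A zero-dimensional stratum $x$ has a vanishing $n$-torus. Integration over this torus is a morphism of mixed Hodge structures $r_x\colon H\to\QQ(-n)$.

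\begin{lem}\label{lRC}
\textup{(a)} We have $r_x\neq0$ if and only if $x$ is essential, and some such $x$ exists.

\textup{(b)} Every essential stratum is rationally connected.
\end{lem}

\begin{proof}
By strictness, $r_x$ is nonzero exactly when $r_x(\omega)$ is. The latter is $(2\pi\ay)^n$ times the residue of $\Omega$ at $x$, which is nonzero exactly when $x$ is essential. By the weight spectral sequence \cite{St}, the $r_x$ together embed $\gr_{2n}H\neq0$ in a sum of copies of $\QQ(-n)$. This proves (a).

By \cite{Fu}, a sequence of flips and divisorial contractions over $C$ leads from $\cx$ to a model $\cx'$ with relatively trivial canonical class, such that $(\cx',X_0')$ is dlt. The curves contracted at each step are $K$-negative, so they lie in the divisor of $\Omega$. Hence the complement of $\sum a_iD_i$ in $\cx$ is an open subset of $\cx'$. An essential stratum $Y$ is therefore birational to a log canonical center $Y'$ of $(\cx',X'_0)$.

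All minimal log canonical centers of this pair are birational to one another \cite[Thm.~4.40]{Ko}. By (a), they are points. Adjunction \cite[Thm.~4.19]{Ko} then gives a projective dlt pair $(Y',\Delta)$ with $K_{Y'}+\Delta\sim_\QQ0$. If $\dim Y'>0$, this pair has a zero-dimensional log canonical center. The variety underlying such a pair is rationally connected \cite{KX}.
\end{proof}

We have no control over the other strata. So we put
\[
U:=X_0\setminus\bigcup_{a_i>0}D_i=\coprod_{Y\text{ essential}}Y^\circ ,
\]
which is open in $X_0$.

\section{The two ends of the limit motive}\label{S3}

\subsection{Weights}\label{S31}

Write $\DM(S)$ for the category of constructible motives over $S$ with rational coefficients \cite{CD}, and $h(Y)=\RG(Y,\QQ)\in\DM(\Qb)$. For each $\sigma$ there is a Hodge realization compatible with the six operations \cite{Tu}. We write $H^i(A)$ for the cohomology of the realization of $A$. After tensoring with $\QQ_\ell$, the underlying Betti realizations for the various $\sigma$ become isomorphic as tensor functors, since each is isomorphic to the $\ell$-adic one.

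An object is \emph{Tate} if it lies in the thick subcategory generated by the $\QQ(j)$. An object of $\DM(\Qb)$ is \emph{pure of weight $p$} if it is a summand of a sum of objects $h(Y)(j)[2j+p]$ with $Y$ smooth and projective. Its $H^i$ is then a pure Hodge structure of weight $i+p$. The basic vanishing \cite{Bon} is
\begin{equation}\label{eorth}
\Hom(P,P')=0\qquad\text{if $P,P'$ are pure of weights $p<p'$.}
\end{equation}

Let $A$ be an iterated extension of pure objects. If a factor of weight $p$ is followed by one of weight $p'\le p$, the extension between them splits by \eqref{eorth}, so the two may be interchanged. We may therefore arrange the factors by increasing weight, and those of equal weight in any order. This gives triangles $A_{\le p}\to A\to A_{\ge p+1}$ and $A_{\le p-1}\to A_{\le p}\to A_p$, where $A_p$ is the sum of the factors of weight $p$.

For an abelian variety $J$, let $h^1(J)$ be the summand of $h(J)$ that carries $H^1$. These motives form a semisimple abelian category, anti-equivalent to abelian varieties up to isogeny. The functor $H^1$ is faithful and exact on it.

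\begin{lem}\label{lsmall}
Let $Z$ be a smooth projective variety over $\Qb$.
\begin{enumerate}
\item[(a)] If $Z$ is rationally connected of dimension $\le2$, then $h(Z)$ is Tate.
\item[(b)] If $Z$ is a curve or a rationally connected threefold, then $h(Z)$ is the sum of a pure Tate motive and a twisted shift of some $h^1(J)$. The latter carries the middle cohomology.
\item[(c)] Suppose that $\dim Z\le2$, or that $Z$ is rationally connected of dimension $\le4$. For each $j$, there is a morphism $h^1(J)(-j)[-2j]\to h(Z)$ that is surjective on $H^{2j+1}$. There is also a morphism $h(Z)\to h^1(J')(-j)[-2j]$ that is injective on $H^{2j+1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) and the case of curves are classical, and the case of threefolds is in \cite{GG}. In (c) the second assertion follows from the first by duality. For $H^1$, use the Albanese map. If $Z$ is rationally connected, then $H^3(Z)$ is the Gysin image of $H^1$ of a resolved divisor \cite{BS}. The remaining odd degrees are reached from these by hard Lefschetz.
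\end{proof}

\subsection{The nearby motive}\label{S32}

Let $\imath\colon X_0\to\cx$ and $\jmath\colon\cx^*\to\cx$ be the inclusions. Let $\mathcal K$ be the Kummer extension of $\QQ(-1)$ by $\QQ$ on $\cx^*$ defined by $s$. Ayoub's unipotent nearby motive is
\[
\Psi=\operatorname{colim}_r\ \imath^*\jmath_*\mathrm{Sym}^r\mathcal K .
\]
It is constructible, hence compact, and it sits in a triangle
\begin{equation}\label{emon}
\imath^*\jmath_*\QQ\longrightarrow\Psi\overset{N}{\longrightarrow}\Psi(-1)
\end{equation}
\cite[\S\S3.5--3.6]{Ay}. The same formula describes the unipotent nearby cycles of mixed Hodge modules \cite[\S2.a]{Sa}. So the \emph{limit motive} $M:=\RG(X_0,\Psi)$ has $H^n(M)=H$. The morphism $N$ realizes to the monodromy logarithm up to a nonzero rational factor, which we absorb. We shall use the maps
\[
M_!:=\RG_c(U,\Psi)\longrightarrow M\longrightarrow M_*:=\RG(U,\Psi).
\]

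\begin{prop}\label{pcells}
The motives $M_!$ and $M_*$ are iterated extensions of objects of the form
\[
h(Z)(-a)[-a-b]\qquad\text{resp.}\qquad h(Z)(a-b-c)[a-b-2c].
\]
Here $Z$ is a stratum of codimension $b\ge0$ in an essential stratum $Y$ of dimension $n-c$, and $0\le a\le c$. These objects are pure of weight $a-b$, resp.\ $b-a$.
\end{prop}

\begin{proof}
Let $\mathcal T\subset\DM(\cx)$ be the thick subcategory generated by the Tate twists of the constant motives on $\cx$ and on the strata. By localization and purity, it contains $\jmath_!\QQ$ and $\jmath_*\QQ$. Hence it contains each $\imath_*\imath^*\jmath_*\mathrm{Sym}^r\mathcal K$. It also contains $\imath_*\Psi$, which by compactness is a retract of one of these. By purity again, the restrictions $\iota^*\Psi$ and $\iota^!\Psi$ along $\iota\colon Y^\circ\to X_0$ are Tate, for every stratum $Y$.

A Tate object on the smooth connected variety $Y^\circ$ has a canonical finite filtration whose quotients are sums of shifts of a single $\QQ(j)$. This uses only the motivic cohomology of $Y^\circ$ in weights $\le0$ \cite{Le}. The quotients can be read from the Hodge realization at a point. The Milnor fiber along $Y^\circ$ is a torus of rank $c$. So $\iota^*\Psi$ is an iterated extension of objects $\QQ(-a)[-a]$ with $0\le a\le c$. By the self-duality of nearby cycles in the realization, $\iota^!\Psi$ is an iterated extension of objects $\QQ(a-c)[a-2c]$ with $0\le a\le c$.

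Now $M_!$ is an iterated extension of the $\RG_c(Y^\circ,\iota^*\Psi)$, and $M_*$ of the $\RG(Y^\circ,\iota^!\Psi)$, for $Y$ essential. Finally, $\RG_c(Y^\circ,\QQ)$ and $\RG(Y^\circ,\QQ)$ are iterated extensions of the $h(Z)[-b]$ and the $h(Z)(-b)[-b]$ respectively.
\end{proof}

Fix an integer $w$ with $n+w=2j+1$ odd. Let $\mathcal A_w$ be the category of motives $h^1(J)(-j)[1-n]$. They are pure of weight $w$, with cohomology in degree $n$.

\begin{defn}\label{dtame}
Let $A$ and $B$ be iterated extensions of pure objects. We say that $A$ is \emph{controlled above $w$} if
\begin{itemize}
\item $A_p$ is Tate for $p>w$;
\item $A_w$ is the sum of a Tate motive and an object of $\mathcal A_w$; and
\item some morphism $A_{w-1}[1]\to Q$, with $Q\in\mathcal A_w$, is injective on $H^n$.
\end{itemize}
Dually, $B$ is \emph{controlled below $w$} if
\begin{itemize}
\item $B_p$ is Tate for $p<w$;
\item $B_w$ is the sum of a Tate motive and an object of $\mathcal A_w$; and
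\item some morphism $Q'\to B_{w+1}[-1]$, with $Q'\in\mathcal A_w$, is surjective on $H^n$.
\end{itemize}
\end{defn}

Twisting by $\QQ(-1)$ replaces $w$ by $w+2$. Both notions are preserved under extension by Tate motives. An object controlled above $w$ is also controlled above $w+2$, and dually.

\begin{prop}\label{pends}
$M_!$ is controlled above $n-3$, and $M_*$ is controlled below $3-n$.
\end{prop}

\begin{proof}
A factor of $M_!$ as in Proposition \ref{pcells} has weight
\[
p=a-b\le c-b=n-(\dim Z+2b).
\]
If $b=0$, then $Z$ is rationally connected by Lemma \ref{lRC}. We apply the three parts of Lemma \ref{lsmall} in turn.

If $p\ge n-2$, then $Z$ is a point or is rationally connected of dimension $\le2$. So the factor is Tate.

If $p=n-3$, the factor can fail to be Tate only when $a=c$ and $(\dim Z,b)$ is $(3,0)$ or $(1,1)$. In both cases its odd cohomology lies in degree $\dim Z+a+b=n$. So the factor is the sum of a Tate motive and an object of $\mathcal A_{n-3}$.

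If $p=n-4$, then either $\dim Z\le2$, or $Z$ is rationally connected of dimension $\le4$. The group $H^{n+1}$ of the factor has odd weight $2n-3$, so it is a twist of an odd cohomology group of $Z$. Lemma \ref{lsmall}(c) supplies the required morphism.

The factors of $M_*$ are the duals of those of $M_!$, tensored with $\QQ(-n)[-2n]$. The second assertion follows.
\end{proof}

\subsection{A factorization}\label{S33}

The next statement is the core of the argument. It assumes nothing about $A_p$ for $p<w-1$, or about $B_p$ for $p>w+1$.

\begin{prop}\label{pfact}
Let $A$ be controlled above $w$, and $B$ controlled below $w$. Let $g\colon A\to B$ be a morphism that induces zero on $\gr_{n+w}H^n$ for one $\sigma$. Then $g$ factors through a Tate motive.
\end{prop}

\begin{proof}
Let $P\subset A_w$ and $P'\subset B_w$ be the summands in $\mathcal A_w$. Ordering the factors as in \S\ref{S31}, we get triangles
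\[
A_-\to A\to A_+,\qquad B_-\to B\to B_+
\]
in which $A_+$ and $B_-$ are Tate, together with triangles
\[
A_{\le w-1}\to A_-\to P\overset{\partial}{\to}A_{\le w-1}[1],\qquad
B_{\ge w+1}[-1]\overset{\partial'}{\to}P'\to B_+\to B_{\ge w+1}.
\]
We claim that the composite $\gamma\colon A_-\to A\to B\to B_+$ is zero.

By \eqref{eorth}, $\gamma$ factors as $A_-\to P\overset{u}{\to}P'\to B_+$ for some $u$. The group $H^n(A_-)$ has weights $\le n+w$, and $H^n(B_+)$ has weights $\ge n+w$. So the hypothesis on $g$ gives $H^n(\gamma)=0$. In other words, $H^n(u)$ maps $\ker H^n(\partial)$ into $\operatorname{im}H^n(\partial')$.

Form the composites
\[
d\colon P\overset{\partial}{\to}A_{\le w-1}[1]\to A_{w-1}[1]\to Q,\qquad
d'\colon Q'\to B_{w+1}[-1]\to B_{\ge w+1}[-1]\overset{\partial'}{\to}P'.
\]
The kernel of $H^n(A_{\le w-1}[1])\to H^n(Q)$ has weights $<n+w$, whereas $H^n(P)$ is pure of weight $n+w$. Hence $\ker H^n(d)=\ker H^n(\partial)$. Dually, $\operatorname{im}H^n(d')=\operatorname{im}H^n(\partial')$.

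The morphisms $u$, $d$ and $d'$ lie in the semisimple abelian category $\mathcal A_w$, on which $H^n$ is faithful and exact. So $u(\ker d)\subset\operatorname{im}d'$. It follows that $u=xd+d'y$ for some $x\colon Q\to P'$ and $y\colon P\to Q'$. The first term factors through $\partial$, so it vanishes on $A_-$. The second factors through $\partial'$, so it vanishes in $B_+$. This proves the claim.

The restriction of $g$ to $A_-$ therefore lifts to a morphism $g_-\colon A_-\to B_-$. Let $T$ be the cone of $(\mathrm{can},-g_-)\colon A_-\to A\oplus B_-$. Then $g$ factors through $T$. Since $T$ is an extension of $A_+$ by $B_-$, it is Tate.
\end{proof}

\section{$K_5$ of the ground field: the constant $\zeta(3)$}\label{S4}

\subsection{From motives to regulators}\label{S41}

The Tate objects of $\DM(\Qb)$ carry a $t$-structure, whose heart is the Tannakian category of mixed Tate motives \cite{Le,DG}. The Hodge realizations $\mathsf M\mapsto\mathsf M_\sigma$ are exact. The canonical fiber functor is $\varpi=\oplus_j\varpi_j$, where $\varpi_j(\mathsf M)=\Hom(\QQ(-j),\gr_{2j}\mathsf M)$. We have $\Ext^1(\QQ(-j),\QQ(0))=K_{2j-1}(\Qb)_\QQ$ for $j\ge1$, and the realizations induce the regulators
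\[
\reg_\sigma\colon K_{2j-1}(\Qb)_\QQ\to\CC/\QQ(j).
\]
We use two consequences of Borel's theorem (\cite{Bor}, \cite[\S2]{DG}). First, the maps $\reg_\sigma$ are jointly injective. Second, for odd $j\ge3$ the image of $K_{2j-1}(\QQ)_\QQ$ is $\QQ\zeta(j)$.

The following is a variant of \cite[Prop.~2.14]{DG}.

\begin{lem}\label{lsub}
Let $\mathsf M$ be a mixed Tate motive, and $L\subset\varpi(\mathsf M)$ a graded subspace. If $L$ comes from a sub-MHS of $\mathsf M_\sigma$ for every $\sigma$, then it comes from a submotive.
\end{lem}

\begin{proof}
Let $\mathfrak g\subset\mathrm{End}(\varpi(\mathsf M))$ be the Lie algebra of the unipotent radical of the Tannaka group of $\mathsf M$. Let $\mathfrak g_\sigma\subset\mathfrak g$ be the corresponding algebra for $\mathsf M_\sigma$. These algebras are graded and nilpotent. Suppose that the $\mathfrak g_\sigma$ do not generate $\mathfrak g$. Then some nonzero homogeneous character of $\mathfrak g$ kills all of them. It defines a nonzero extension of some $\QQ(-j)$ by $\QQ(0)$ all of whose regulators vanish, which is impossible. So the $\mathfrak g_\sigma$ generate $\mathfrak g$, and $L$ is stable under $\mathfrak g$.
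\end{proof}

\begin{defn}\label{dbridge}
An \emph{$m$-bridge} is a diagram $A\to M\to B$ in $\DM(\Qb)$ with the following two properties.
\begin{enumerate}
\item[(i)] For every $\sigma$, the image $H'$ of $H^n(A)\to H$ is stable under $N$ and surjects onto $\gr_{2n}H$. The kernel $H''$ of $H\to H^n(B)$ is stable under $N$ and meets $W_0H$ trivially.
\item[(ii)] The composite $A\to M\xrightarrow{N^{n-m}}M(m-n)\to B(m-n)$ factors through a Tate motive.
\end{enumerate}
\end{defn}

\begin{prop}\label{pmot}
Given an $m$-bridge, there is a mixed Tate motive $\mathsf E$ over $\Qb$ whose realization at every $\sigma$ is
\[
E:=N^{n-m}H'/(H''\cap N^{n-m}H').
\]
The graded pieces of $E$ in weights $0$ and $2m$ have rank one. If $(S_m)$ holds, there is a submotive $\mathsf G\subset\mathsf E$ with $\mathsf G_\sigma=G_\sigma$ for all $\sigma$. The action of $N$ on $\varpi(\mathsf G)$ does not depend on $\sigma$.
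\end{prop}

\begin{proof}
Let $\mathsf T$ be the $n$-th cohomology object of the Tate motive in (ii). Let $I_\sigma\subset\mathsf T_\sigma$ be the image of $H^n(A)$, and let $K_\sigma$ be the kernel of $\mathsf T_\sigma\to H^n(B)(m-n)$. Then $E(m-n)=I_\sigma/(I_\sigma\cap K_\sigma)$.

Both subspaces are defined by morphisms of motives, so they correspond under the $\ell$-adic comparison isomorphisms. Hence the graded subspaces of $\varpi(\mathsf T)$ that they define are independent of $\sigma$. By Lemma \ref{lsub} they come from submotives, and this gives $\mathsf E$. Since $N$ is a morphism of motives $M\to M(-1)$, the same comparison shows that its action on $\varpi(\mathsf E)$ is independent of $\sigma$. The assertion on ranks follows from (i).

Assume $(S_m)$. By strictness, $H'_\CC$ contains $\omega$. So $H'\cap V$ is stable under $N$ and is not killed by $N^n$. Comparing dimensions gives $N^{n-m}(H'\cap V)=G$. The subspace $G\cap H''$ is stable under $N$ and does not contain the socle $W_0H$ of $G$, so it is zero. Thus $G$ embeds in $E$. The corresponding graded subspace of $\varpi(\mathsf E)$ is generated under $N$ by the line $\varpi_m(\mathsf E)$, and so it is independent of $\sigma$. Lemma \ref{lsub} applies again.
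\end{proof}

\begin{prop}\label{preg}
Let $m=3$ or $5$. Assume $(S_m)$, and assume that for each $c\in\Qb^\times$ there is an $m$-bridge for the parameter $ct$. Then there is a class $\kappa_m\in K_{2m-1}(k)_\QQ$ such that $\lambda_m\equiv\reg_\sigma(\kappa_m)$ modulo $\QQ(m)$, for every $\sigma$.
\end{prop}

\begin{proof}
Apply Proposition \ref{pmot} for the parameter $t$. The motive $W_2\mathsf G$ is a Kummer extension. So there is a $c\in\Qb^\times$ with $\lambda_1\equiv\log\sigma(c)$ modulo $\QQ(1)$ for all $\sigma$. Replace $t$ by $ct$, and let $\mathsf G$ now denote the motive for this parameter. By Lemma \ref{lH}(a,b), the class of $\lambda_m$ is unchanged, while $\lambda_1\in\QQ(1)$ and $\lambda_2\in\QQ(2)$ for all $\sigma$.

Write $m=2r+1$, so that $r\le2$. By Lemmas \ref{lH}(c) and \ref{lsub}, the motives $W_{2r}\mathsf G$ and $\mathsf G/W_{2r}\mathsf G$ are split. The extension class of $\mathsf G$ therefore has a component in $\Ext^1(\gr_{2m}\mathsf G,\gr_0\mathsf G)$. Use $N^m$ to identify this group with $K_{2m-1}(\Qb)_\QQ$. By Lemma \ref{lH}(c), we obtain a class $\kappa_m$ with $\reg_\sigma(\kappa_m)=\lambda_m$ for every $\sigma$.

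The class of $\lambda_m$ depends only on the complex family, hence only on $\sigma|_k$. So $\kappa_m$ and its conjugates under $\mathrm{Gal}(\Qb/k)$ have the same regulators, and they are equal. Rational $K$-theory satisfies Galois descent, so $\kappa_m\in K_{2m-1}(k)_\QQ$.
\end{proof}

\subsection{Arbitrary Calabi--Yau families}\label{S42}

\begin{thm}\label{t3}
Consider a maximal degeneration of Calabi--Yau $n$-folds over $k$, with $n\ge3$ and $\gr_3H=0$. Then $M_!\to M\to M_*$ is a $3$-bridge. In particular, a subquotient of $N^{n-3}H$ containing its pieces of weights $0$ and $6$ is the realization of a mixed Tate motive over $\Qb$. If $(S_3)$ holds, then $\lambda_3$ is the regulator of a class in $K_5(k)_\QQ$.
\end{thm}

\begin{proof}
We first check (ii). By Proposition \ref{pends}, $M_!$ is controlled above $n-3$, and $M_*(3-n)$ is controlled below $(3-n)+2(n-3)=n-3$. On $\gr_{2n-3}H^n$, the composite in (ii) factors through $\gr_{2n-3}H$. This group has the same rank as $\gr_3H=0$. So Proposition \ref{pfact} applies.

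For (i), the subspaces $H'$ and $H''$ are stable under $N$ because $N$ acts on $\Psi$. Put $F=X_0\setminus U$, so that $H'$ is the kernel of $H\to H^n(F,\Psi)$. As in the proof of Proposition \ref{pcells}, a stratum $Y$ of positive dimension contributes only weights $\le2n-1$ to $H^n_c(Y^\circ,\Psi)$. Hence $\gr_{2n}H^n(F,\Psi)$ embeds in the sum of the stalks $H^n(\Psi_x)$ over the zero-dimensional strata $x\in F$. The restriction from $H$ to such a stalk is $r_x$, which is zero by Lemma \ref{lRC}(a). So $H'$ surjects onto $\gr_{2n}H$.

By Verdier duality, $H''$ is the orthogonal complement of $H'$ under the intersection form. This form pairs $W_0H$ perfectly with $\gr_{2n}H$. Hence $H''\cap W_0H=0$.

The argument applies to every parameter $ct$. The remaining assertions follow from Propositions \ref{pmot} and \ref{preg}.
\end{proof}

Theorem \ref{tA} now follows from Example \ref{ex}(b), Lemma \ref{lH}(b) and Borel's theorem.

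\begin{rem}
Let $n=4$, and suppose that $\cv$ has rank five and $\gr_3H=0$. Then $\lambda_4\in\QQ(4)$ by Lemma \ref{lH}(b). So the Zeta Value Conjecture holds in full for such fourfolds.
\end{rem}

\section{Tempered Laurent polynomials: the constant $\zeta(5)$}\label{S5}

\subsection{Landau--Ginzburg models}

We use the setting of \cite[\S\S3--4]{GKS}, with the normal crossing condition of \cite[\S6]{GKS} made explicit. Our $n$ is the dimension of the fibers. Write $\mathrm{dlog}(\underline x)=\frac{dx_0}{x_0}\wedge\dots\wedge\frac{dx_n}{x_n}$.

\begin{defn}\label{dLG}
An \emph{LG-model} for $\phi\in k[x_0^{\pm1},\dots,x_n^{\pm1}]$ is a smooth projective variety $\cx\supset\mathbb G_m^{n+1}$ such that
\begin{itemize}
\item $t=1/\phi$ extends to a morphism $\cx\to\PP^1$ with connected fibers;
\item the fiber $X_0$ is a reduced simple normal crossing divisor; and
\item the divisor of $\mathrm{dlog}(\underline x)$ is $-X_0$.
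\end{itemize}
Its \emph{variable cohomology} $\cv$ is the complement of the constant part in the $n$-th cohomology of the smooth fibers. We call $\phi$ \emph{tempered} if the symbol $\{x_0,\dots,x_n\}$ extends, over $\Qb$, to a class
\[
\xi\in H^{n+1}_{\mathcal M}(\cx\setminus X_0,\QQ(n+1)).
\]
\end{defn}

See \cite{GKS,Ov} for classes of examples. The smooth fibers are Calabi--Yau, and the model is already semistable at $0$. All its strata are essential, so $M_!=M=M_*$.

The form $\mathrm{dlog}(\underline x)$ shows that $H^{n+1}(\cx\setminus X_0)$ has a nonzero piece of weight $2n+2$. Hence $X_0$ has a zero-dimensional stratum $x$. The residue of $\Omega$ at $x$ is nonzero, so $r_x\ne0$ and the degeneration is maximal. The constant part contributes only weight $n$ to $H$, and therefore $\Omega_t$ lies in $\cv$.

\subsection{Lengthening the two ends}

\begin{thm}\label{t5}
Let $\phi$ be tempered, with an LG-model over $k$, and let $n\ge3$. Then there is a $3$-bridge. If $n\ge5$ and $\gr_3H=0$, there is also a $5$-bridge. If $\cv$ has rank $n+1$, then $\lambda_3$ is the regulator of a class in $K_5(k)_\QQ$, and for $n\ge5$ the constant $\lambda_5$ is the regulator of a class in $K_9(k)_\QQ$.
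\end{thm}

\begin{proof}
Put $L=\RG(X_0,\imath^*\jmath_*\QQ)$. This is the motive of a punctured neighborhood of $X_0$. By \eqref{emon} there is a triangle
\begin{equation}\label{eL}
L\to M\overset{N}{\to}M(-1).
\end{equation}
Since $\imath^!\jmath_!=\imath^*\jmath_*[-1]$, duality gives $L^\vee\cong L(n+1)[2n+1]$. So $\xi$ defines a morphism and its transpose,
\[
\xi\colon\QQ(-n)[-n]\to L(1)[1],\qquad\varepsilon\colon L\to\QQ[-n].
\]
The cohomology class of $\xi$ lies in $F^{n+1}$, so it is represented by the logarithmic form $\mathrm{dlog}(\underline x)$. This form has a nonzero period on the small $(n+1)$-torus around $x$. Hence $\xi$ and $\varepsilon$ are both nonzero on $H^n$. (The map $\varepsilon$ is a motivic form of the splitting used in \cite[\S6]{GKS}.)

Pull back the triangle $M(1)\overset{N}{\to}M\to L(1)[1]$ along $\xi$, and push out \eqref{eL} along $\varepsilon$. This gives triangles
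\[
M(1)\to A\to\QQ(-n)[-n],\qquad\QQ[-n]\to B\to M(-1),
\]
together with maps $A\to M\to B$. The composites $M(1)\to A\to M$ and $M\to B\to M(-1)$ are both $N$.

We check (i) of Definition \ref{dbridge}. We have $H'\supset NH$ and $H''\subset\ker N$, so both are stable under $N$. The connecting map $\QQ(-n)\to H^{n+1}(M)(1)$ is zero, because $F^{n+1}H^{n+1}(M)=0$. So $H^n(A)$ surjects onto $\QQ(-n)$, which $\xi$ embeds in $H^{n+1}(L)(1)$. The resulting map from $H^n(A)$ factors through $H$, and hence $H'$ surjects onto $\gr_{2n}H$.

The cohomology of $M(-1)$ has weights $\ge2$. Therefore $W_0H^n(L)=W_0H$, and $\QQ\to H^n(B)$ is injective. The map $\varepsilon$ is nonzero on $W_0H^n(L)$ by strictness. So $W_0H$ injects into $H^n(B)$, which completes the proof of (i).

By Proposition \ref{pends}, $M$ is controlled above $n-3$ and below $3-n$. Hence $A$ is controlled above $n-5$, and $B$ is controlled below $5-n$. Let $m\in\{3,5\}$ with $m\le n$. Then $A$ is controlled above $n-m$, and $B(m-n)$ is controlled below $n-m$.

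The group $\gr_{2n-m}H^n(A)$ is a quotient of $(\gr_{2n-m+2}H)(1)$. For $m=3$ this vanishes, because it has odd weight and $M_{n-1}$ is Tate. For $m=5$ it vanishes if $\gr_3H=0$. In either case Proposition \ref{pfact} gives (ii).

Finally, suppose that $\cv$ has rank $n+1$. Then $(S_m)$ holds for all $m\le n$. Moreover $H$ is the sum of $V$, which has even weights, and a pure Hodge structure of weight $n$. So $\gr_3H=0$ when $n\ge5$. Nothing above changes if $t$ is replaced by $ct$, and Proposition \ref{preg} applies.
\end{proof}

Theorem \ref{tB} follows, using Lemma \ref{lH}(b) for even $j$ and Borel's theorem for $j=3,5$.

\section{Higher weights}\label{S6}

We close with two comments on what has not been proved.

\begin{rem}
The method stops at the essential strata of dimension four. The middle motive of a rationally connected fourfold can contain a twist of the transcendental motive of a surface. In the LMHS these contributions may cancel against those of other strata. To make them cancel in the limit motive, one would need a statement like Bloch's conjecture for correspondences between surfaces. The obstruction thus lies in motives that Hodge theory does not see. It first matters for $\lambda_5$. The class $\xi$ moves it two steps away from each end, so that for tempered models it first matters for $\lambda_7$.
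\end{rem}

\begin{rem}
The Ap\'ery constants of \cite{GKS} are extension classes in the monodromy-invariant part of the LMHS, or limits of higher normal functions. They are not carried by the long Jordan block, so powers of $N$ do not reach them, and our theorems do not apply to them directly. The theorems concern the other constants at the north pole, those recorded by the Gamma class. For these, in weights three and five, the appeal to Borel's theorem needs neither the Beilinson--Hodge conjecture nor an explicit cycle beyond the coordinate symbol.
\end{rem}

\end{document}
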